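\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\detp}{\det{}'}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{On the torsion in the homology of finite index subgroups of $\SL_3(\ZZ)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the upper bound in the Bergeron--Venkatesh conjecture for $\SL_3(\ZZ)$ with trivial coefficients: if $\Gamma$ has index $I$ then $\log|H_2(\Gamma,\ZZ)_{\tors}|\le(\zeta(3)/(128\pi^2)+o(1))I$. As an application we obtain a power saving for the mod $2$ homology in the $2$-adic tower of $\SL_3(\ZZ)$, and in the top degree for every $\SL_n(\ZZ)$ with $n\ge3$.
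\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ range over all subgroups of finite index $I$ in $G=\SL_3(\ZZ)$. We prove the following bounds on the torsion in the integral homology of $\Gamma$, where the terms $o(1)$ and $o(I)$ refer to $I\to\infty$.

\begin{theorem}\label{ONE}~
\begin{enumerate}
\item[(i)] $\displaystyle \log|H_2(\Gamma,\ZZ)_{\tors}|\le\Bigl(\frac{\zeta(3)}{128\pi^2}+o(1)\Bigr)I$.\medskip
\item[(ii)] $\log|H_n(\Gamma,\ZZ)_{\tors}|=o(I)$ for each fixed $n\ne2$.
\end{enumerate}
\end{theorem}

Free resolutions such as those of Dutour Sikiri\'c, Ellis and Sch\"urmann \cite{DES} give the homology of one subgroup at a time. Bergeron and Venkatesh \cite{BV} predicted how the torsion behaves as the subgroup shrinks. For $\SL_3(\ZZ)$ their conjecture, in the form studied in \cite{AGMY,ABFG}, asserts (ii) and asserts that $I^{-1}\log|H_2(\Gamma,\ZZ)_{\tors}|$ tends to $\vol(G\backslash X)\,\tau$. Here $X=\SL_3(\RR)/\SO(3)$ and $\tau$ is its analytic $L^2$-torsion per unit volume. This limit is the constant in (i), so Theorem \ref{ONE} is the upper half of the conjecture. We do not prove the matching lower bound.

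The new statement is (i). Part (ii) is known for $n=1$ by \cite{AGN,ABFG} and is routine for $n\ge3$. The closest earlier result is L\^e's upper bound $\vol/6\pi$ for torsion growth in covers of $3$-manifolds \cite{Le}. We know of no earlier bound with the predicted non-zero constant for trivial coefficients in higher rank. (For lower bounds with strongly acyclic coefficients see \cite{BV} in the cocompact case, and \cite{MR,Ber} in $\QQ$-rank one.)

The proof has four steps. In Section \ref{sectwo} we use the well-rounded retract to bound the torsion by three determinants, the torsion in $H_1$, and a regulator. Determinants of finite quotients need not converge to their $L^2$-analogues \cite{Kam2}, but they are upper semicontinuous. This suffices for two of ours, and property (T) deals with the third.

In Section \ref{secthree} we show that the regulator is subexponential. (The role of regulators in torsion growth is explained in \cite{BV,BSV}.) We use a chain of commuting elementary matrices. Such chains were used to bound $H_1$ by Ab\'ert, Gelander and Nikolov \cite{AGN}, and our elimination argument is a form of their rewiring and of the rebuilding of \cite{ABFG}.

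The third step, in Sections \ref{secfour} and \ref{secfive}, evaluates the resulting $L^2$-torsion $\rho$, which is defined in Section \ref{sectwo}.

\begin{proposition}\label{TWO}
The well-rounded retract of $G$ is $L^2$-acyclic and of determinant class, and
$$\rho=\vol(G\backslash X)\,\tau=\frac{\zeta(3)}{128\pi^2}=0.000951\ldots$$
\end{proposition}

(For hyperbolic manifolds of finite volume the first equality is due to L\"uck and Schick \cite{LS}, whose idea of exhausting the manifold we follow. Kammeyer \cite{Kam1} treated non-uniform lattices of positive even deficiency; here the deficiency is $1$. Our numerical value is larger than the figure $0.00073\ldots$ used for the same constant in \cite{AGMY}, so we derive it in full and check the normalization independently.)

The last step, in Section \ref{secsix}, passes from quotients of the retract to group homology by the Leray spectral sequence.

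\medskip
The constant in Theorem \ref{ONE} is small enough to have a consequence for mod $2$ homology. Let $\Gamma_n(2^k)$ be the principal congruence subgroup of level $2^k$ in $\SL_n(\ZZ)$. Its index has order of magnitude $2^{(n^2-1)k}$.

\begin{theorem}\label{THREE}~
\begin{enumerate}
\item[(i)] $\dim H_j(\Gamma_3(2^k),\FF_2)=O(2^{7k})$ for all $j$.\medskip
\item[(ii)] $\dim H_{n(n-1)/2}(\Gamma_n(2^k),\FF_2)=O(2^{(n^2-2)k})$ for each $n\ge3$.
\end{enumerate}
\end{theorem}

Thus the completed mod $2$ homology of $\SL_3(\ZZ)$ has rank zero in every degree, as predicted by Calegari and Emerton \cite{CE}. For $\PSL_4(\ZZ)$, part (ii) concerns the top degree of the $6$-dimensional complex of \cite{DES}. The proof is in Section \ref{secseven}.

\section{The well-rounded retract and its determinants}\label{sectwo}

We regard $X$ as the space of positive definite symmetric $3\times3$ matrices of determinant $1$ and write $|v|_x=(v^txv)^{1/2}$. The forms whose shortest non-zero integer vectors span $\RR^3$ make up a contractible $3$-dimensional cell complex. The group $G$ acts on it with finite stabilizers and finitely many orbits of cells \cite{Sou,Ash}. Let $W$ be its barycentric subdivision, with simplices oriented equivariantly.

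We use two known facts about $G$.
\begin{itemize}
\item[(F)] For each $g\ne1$ in $G$, the number of cosets in $\Gamma\backslash G$ fixed by $g$ is $o(I)$. This follows from \cite{7s}; see \cite[Section 1.1]{ABFG}.
\item[(T)] $H^1(G,\pi)=0$ for every unitary representation $\pi$ \cite{BHV}. In particular $H_1(\Gamma,\ZZ)$ is finite.
\end{itemize}

For a lattice $A$ in a Euclidean space let $\vol(A)$ be its covolume in its real span. Every subgroup $A$ of $\ZZ^m$ has $\vol(A)\ge1$. We write $\bar A=\ZZ^m\cap\RR A$. If $d$ is an integer matrix and $\detp d$ is the product of its non-zero singular values, then \cite[Section 2]{BV}
\begin{equation}\label{det}
\detp d=|(\coker d)_{\tors}|\cdot\vol(\overline{\im d})\cdot\vol(\ker d).
\end{equation}

Let $\partial_n$ be the boundary maps in the cellular chain complex of $\Gamma\backslash W$, with the orbits of simplices as orthonormal basis. Their norms are bounded independently of $\Gamma$. Put
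$$T_n=|H_n(\Gamma\backslash W,\ZZ)_{\tors}|,\qquad R_n=\vol(\ker\partial_n)/\vol(\overline{\im\partial_{n+1}}).$$
The \emph{regulator} $R_n$ is the covolume of the integral homology in $H_n(\Gamma\backslash W,\RR)$ for the quotient metric.

\begin{lemma}\label{reid}
$\displaystyle T_2\le T_2R_3\le T_1R_2\,\frac{\detp\partial_1\,\detp\partial_3}{\detp\partial_2}$.
\end{lemma}

\begin{proof}
The torsion of $\coker\partial_{n+1}$ has order $T_n$, and $T_0=1$. So \eqref{det} gives
$$\frac{\detp\partial_1\,\detp\partial_3}{\detp\partial_2}=\frac{T_2R_1R_3}{T_1R_2}\,\vol(\overline{\im\partial_1}).$$
The last factor and $R_3=\vol(\ker\partial_3)$ are at least $1$, and $R_1=1$ by (T).
\end{proof}

Now consider the $\ell^2$-chains of $W$, with boundary maps $\partial_n^{(2)}$. An equivariant operator $A$ on $n$-chains has trace $\sum_\sigma|G_\sigma|^{-1}\langle A\sigma,\sigma\rangle$, where $\sigma$ runs over representatives of the $G$-orbits of $n$-simplices. Let $\mu_n$ be the spectral measure of $\partial_n^{(2)*}\partial_n^{(2)}$ for this trace, and set
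$$\log\det\partial_n^{(2)}=\frac12\int_{(0,\infty)}\log\lambda\,d\mu_n,\qquad
\rho=\log\det\partial^{(2)}_1-\log\det\partial^{(2)}_2+\log\det\partial^{(2)}_3 .$$
The next lemma uses the first assertion of Proposition \ref{TWO}, whose proof in Section \ref{secfour} does not depend on it.

\begin{lemma}\label{limit}
The Betti numbers $b_n$ of $\Gamma\backslash W$ are $o(I)$, and
$$\log\detp\partial_1-\log\detp\partial_2+\log\detp\partial_3\le(\rho+o(1))I.$$
\end{lemma}

\begin{proof}
Fix $r$. By (F), all but $o(I)$ orbits of simplices have trivial stabilizer in $\Gamma$ and an $r$-neighbourhood that embeds in $\Gamma\backslash W$. Hence the moments of the eigenvalue counting measure of $\partial_n^*\partial_n$, divided by $I$, converge to those of $\mu_n$. The supports are uniformly bounded, so the measures converge weakly. The same holds for the Laplacians. Their limit measures have no atom at $0$ by $L^2$-acyclicity, so $b_n=o(I)$.

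Discarding the eigenvalues below some $\varepsilon<1$ can only increase $\detp\partial_n$. Letting first $I\to\infty$ and then $\varepsilon\to0$ through points that are not atoms of $\mu_n$, we get
$$\limsup I^{-1}\log\detp\partial_n\le\log\det\partial_n^{(2)}.$$

It remains to show that for $n=2$ we have convergence. This follows from weak convergence if the non-zero singular values of $\partial_2$ are bounded below independently of $\Gamma$.

The cochain complex of $\Gamma\backslash W$ is $\Hom_G(C_*(W),\ell^2(G/\Gamma))$, and the natural norms on the two agree up to a bounded factor. If there were no lower bound, we would have subgroups $\Gamma_k$ and unit $1$-cochains $v_k$ with values in $\ell^2(G/\Gamma_k)$, orthogonal to all coboundaries, with $\|\delta v_k\|\to0$. Let $\pi$ be an ultraproduct of these representations. Then $(v_k)$ is a unit cocycle in $\Hom_G(C_1(W),\pi)$ orthogonal to all coboundaries. Since the stabilizers in $W$ are finite, this gives $H^1(G,\pi)\ne0$, contrary to (T).
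\end{proof}

\section{Commuting elementary matrices}\label{secthree}

The group $G$ is generated by the elementary matrices
$$(x_1,\dots,x_6)=(e_{12},\,e_{13},\,e_{23},\,e_{21},\,e_{31},\,e_{32}),$$
and $x_i$ commutes with $x_{i+1}$. Fix a finite presentation on these generators which includes these five commutators. Let $F_2\to F_1\to F_0$ be the associated beginning of a free $\ZZ G$-resolution of $\ZZ$. Fix also a $\ZZ G$-chain map $\phi\colon F_*\to C_*(W)$ lifting the identity of $\ZZ$.

\begin{lemma}\label{reg}
We have $\log T_1\le\log|H_1(\Gamma,\ZZ)|=o(I)$ and $\log R_2\le o(I)$.
\end{lemma}

\begin{proof}
The first inequality holds because $H_1(\Gamma\backslash W,\ZZ)$ is a quotient of $H_1(\Gamma,\ZZ)$.

The complex $F_*\otimes_{\ZZ\Gamma}\ZZ$ is the chain complex of a $2$-complex with vertex set $\Gamma\backslash G$ and edges $(v,i)$ from $v$ to $vx_i$. We call $i$ the label of this edge. Among the $2$-cells are squares $[v,i]$, for $1\le i\le5$, with
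$$d[v,i]=(vx_i,i+1)-(v,i+1)+(v,i)-(vx_{i+1},i).$$
The boundary map $d$ on $2$-chains has rank $5I+1$, by (T). Both $d$ and the map induced by $\phi$ have norms bounded independently of $\Gamma$. Below, $C\ge1$ denotes constants independent of $\Gamma$ and of the integer $L\ge2$, which we now fix.

For each $i\le5$, cut every cycle of length $m$ of the permutation $x_i$ of $\Gamma\backslash G$ into $\lceil m/L\rceil$ arcs of at most $L$ vertices. By (F), applied to the powers of $x_i$, there are $o(I)$ cycles. So the number of arcs for each $i$ is at most $a=I/L+o(I)$.

Whenever $vx_i$ follows $v$ in one of these arcs, pair the square $[v,i]$ with the edge $(vx_i,i+1)$. There are at least $5I-5a$ pairs. Listing the paired cells first, write
$$d=\begin{pmatrix}D&E\\E'&E''\end{pmatrix}.$$
Ordered by labels, $D$ is block bidiagonal with five diagonal blocks. Each diagonal block is a direct sum of difference operators along arcs, so it is unitriangular and its inverse has norm at most $L$. The other blocks have norm at most $2$. Hence $D^{-1}$ is an integer matrix of norm at most $31L^5$.

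The Schur complement $S=E''-E'D^{-1}E$ is therefore an integer matrix of norm at most $CL^5$ and rank at most $5a+1$. We have $\coker d\cong\coker S$, and $y\mapsto(-D^{-1}Ey,y)$ is an isomorphism from $\ker S$ to $\ker d$. The torsion of $\coker d$ is $H_1(\Gamma,\ZZ)$, so \eqref{det} gives
\begin{equation}\label{schur}
|H_1(\Gamma,\ZZ)|\cdot\vol(\ker S)\le\detp S\le(CL^5)^{5a+1}.
\end{equation}

Consider the linear map
$$\theta\colon\ker S\otimes\RR\longrightarrow H_2(\Gamma\backslash W,\RR),\qquad y\longmapsto[\phi(-D^{-1}Ey,y)].$$
It has norm at most $CL^5$. It is onto, because $\ker d$ maps onto $H_2(\Gamma,\ZZ)$ and $\phi$ induces an isomorphism $H_2(\Gamma,\RR)\to H_2(\Gamma\backslash W,\RR)$. So $\theta(\ker S)$ has finite index in the lattice of integral classes. It follows that
$$R_2\le\vol(\theta(\ker S))=\detp\theta\cdot\frac{\vol(\ker S)}{\vol(\ker S\cap\ker\theta)}\le(CL^5)^{b_2}\vol(\ker S).$$
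Since $b_2=o(I)$, this and \eqref{schur} show that both $I^{-1}\log|H_1(\Gamma,\ZZ)|$ and $I^{-1}\log R_2$ have upper limit at most $5L^{-1}\log(CL^5)$. Now let $L\to\infty$.
\end{proof}

\section{Truncating and doubling the symmetric space}\label{secfour}

In this section we prove Proposition \ref{TWO} apart from the numerical value. We work with the torsion-free subgroup $\Gamma_0$ of level $3$. Passing to it multiplies $\rho$ and $\vol(G\backslash X)$ by the same index. Constants $C$, $\kappa$, $\beta$ are positive and independent of the parameter $T$.

\begin{lemma}\label{fun}
There is a smooth $G$-invariant function $f\ge0$ on $X$, proper on $G\backslash X$, such that
\begin{enumerate}
\item[(i)] $\nabla^kf$ is bounded for each $k\ge1$;
\item[(ii)] $|\nabla f|\ge\kappa$ where $f\ge1$;
\item[(iii)] $\vol(\Gamma_0\backslash\{f\ge T\})\le Ce^{-3T/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
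Let $\psi$ be a smooth non-increasing function equal to $1$ on $(0,\frac12]$ and to $0$ on $[1,\infty)$. Put
$$\Phi(x)=\sum_{0\ne v\in\ZZ^3}\frac{\psi(|v|_x)}{|v|_x},\qquad f=\log(1+\Phi).$$
Properness follows from Mahler's criterion.

By homogeneity the derivatives of $\log|v|_x$ of positive order are bounded uniformly in $v$ and $x$. So the $k$-th derivative of each summand is at most $C_k/|v|_x$, and vanishes if $|v|_x\ge1$. The sum of $1/|v|_x$ over $0<|v|_x\le\frac12$ is at most $\Phi$. Covering the unit ball by boundedly many balls of radius $\frac14$ shows that it contains at most $C(1+\Phi)$ lattice points. Thus $|\nabla^k\Phi|\le C'_k(1+\Phi)$, which gives (i).

By Hadamard's inequality the integer vectors with $|v|_x<1$ span a subspace of dimension $m\le2$. If $\Phi(x)>0$ then $m\ge1$. As in Ash's retraction, multiply lengths by $e^{(3-m)s}$ on this subspace and by $e^{-ms}$ on its orthogonal complement. Along this geodesic $d\Phi/ds\le-\Phi$ at $s=0$. This gives (ii).

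If $\lambda_1\le1$ is the shortest length of a non-zero integer vector then $\Phi\le C\lambda_1^{-4}$. The set where $\lambda_1\le t$ has volume $O(t^3)$ by Siegel's mean value theorem \cite{Sie}. This gives (iii).
\end{proof}

For $T\ge3$ let $X_T=\{f\le T\}$. The flow $\varphi_s$ of $\nabla f/|\nabla f|^2$ on $\{f\ge1\}$ increases $f$ at unit rate and satisfies $\|D\varphi_s\|\le e^{C|s|}$. So $X_T$ is a cocompact equivariant deformation retract of $X$, with a collar $\partial X_T\times[-1,0]$ given by the flow.

Using a fixed cutoff in $s$, interpolate on this collar between the given metric near $s=-1$ and the product metric near $s=0$. Let $Z_T$ be the resulting Riemannian double of $X_T$. By Lemma \ref{fun}(i) and (ii), the manifolds $Z_T$ have bounded geometry uniformly in $T$. (This concerns $Z_T$ itself, not its quotient by $\Gamma_0$.)

On $Z_T$ or on $X$, let $\Delta$ be the Laplacian on forms of all degrees. For $t_0\ge1$ put
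$$\Theta(t,x)=\sum_k(-1)^kk\,\tr e^{-t\Delta_k}(x,x),\qquad
\ell_{t_0}(x)=\frac12\frac{d}{ds}\Big|_{s=0}\frac1{\Gamma(s)}\int_0^{t_0}t^{s-1}\Theta(t,x)\,dt .$$
The analytic $L^2$-torsion density is $\ell_{t_0}+\frac12\int_{t_0}^\infty\Theta\,dt/t$. On $X$ it is the constant $\tau$.

We use the following standard consequences of bounded geometry and finite propagation speed \cite{CGT}, \cite[Section 2]{LS}. The functions $\tr e^{-\Delta}(x,x)$ and, for fixed $t_0$, $\ell_{t_0}(x)$ are bounded on $Z_T$ uniformly in $T$. Moreover, if the ball of radius $r$ about $x$ is isometric to a ball in $X$, then $\ell_{t_0}(x)$ differs from its value $\ell^X_{t_0}$ on $X$ by an amount that tends to $0$ as $r\to\infty$.

Let $N_T(\lambda)$ and $N_X(\lambda)$ be the von Neumann $\Gamma_0$-dimensions of the spectral subspaces of $\Delta$ for $[0,\lambda]$ on $Z_T$ and on $X$. The space $X$ has no $L^2$-harmonic forms and has positive Novikov--Shubin invariants \cite{Olb}. So $N_X(\lambda)\le C\lambda^\beta$ for bounded $\lambda$, where we may take $\beta\le\frac14$. In particular $\ell^X_{t_0}\to\tau$ as $t_0\to\infty$.

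\begin{lemma}\label{spec}~
\begin{enumerate}
\item[(i)] $N_T(\lambda)\le C(\lambda^\beta+e^{-\beta T})$ for $0\le\lambda\le1$.
\item[(ii)] $N_T(\lambda)\le N_3(e^{CT}\lambda)$ and $N_T(0)=N_3(0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $P$ be the spectral projection for $[0,\lambda]$, and let $U\subset Z_T$ be the set where $f\ge T-2$. Since $\tr P(x,x)\le e\tr e^{-\Delta}(x,x)$, Lemma \ref{fun}(iii) shows that $P1_UP$ has $\Gamma_0$-trace at most $Ce^{-3T/4}$.

Put $\varepsilon=e^{-T/4}<\frac12$ and let $\mathcal E\subset\im P$ be the spectral subspace of $P1_UP$ for $[0,\varepsilon^2]$. It has codimension at most $Ce^{-T/4}$ in $\im P$, and $\|1_Uu\|\le\varepsilon\|u\|$ for $u\in\mathcal E$.

Let $\chi$ be a fixed cutoff function of $f-T$, equal to $1$ off $U$ and to $0$ where $f\ge T-1$. For $u\in\mathcal E$ we may view $\chi u$ as a form on two copies of $X$, and
$$\|\chi u\|\ge\tfrac12\|u\|,\qquad\|(d+d^*)\chi u\|\le(\sqrt\lambda+C\varepsilon)\|u\|.$$
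So $u\mapsto\chi u$, followed by the spectral projection for $[0,4(\sqrt\lambda+C\varepsilon)^2]$, is injective on $\mathcal E$. Therefore $\dim\mathcal E\le2N_X(4(\sqrt\lambda+C\varepsilon)^2)$, and (i) follows.

(ii) Let $\eta$ be smooth and non-decreasing, equal to $0$ on a neighbourhood of $(-\infty,1]$ and to $1$ on $[2,\infty)$. The map $x\mapsto\varphi_{(T-3)\eta(f(x))}(x)$ respects the collars. It induces an equivariant diffeomorphism $Z_3\to Z_T$ which is $e^{CT}$-bilipschitz. The spectral density functions have a variational description involving only $d$ and the $L^2$-norms \cite[Section 2.1]{Lu}, and (ii) follows.
\end{proof}

Taking $\lambda=0$ and $T\to\infty$ shows that every $Z_T$ is $L^2$-acyclic. So is its retract $X_T$, and then so is $\partial X_T$ by the Mayer--Vietoris sequence.

Since $\Gamma_0$ is residually finite, all cocompact free $\Gamma_0$-complexes are of determinant class, and in the acyclic case their $L^2$-torsion $\rho^{(2)}$ is a homotopy invariant \cite[Theorems 3.93 and 13.3]{Lu}. Both $W$ and $X_T$ are contractible, so $W$ is $L^2$-acyclic and $\rho^{(2)}(X_T)=[G:\Gamma_0]\rho$. By Poincar\'e duality the $4$-manifold $\partial X_T$ has zero $L^2$-torsion, so the sum formula \cite[Theorem 3.93]{Lu} gives $\rho^{(2)}(Z_T)=2[G:\Gamma_0]\rho$.

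The analytic and cellular spectral densities agree near $0$ up to dilation \cite[Theorem 2.68]{Lu}. Hence $\int_0^1N_3(\lambda)\,d\lambda/\lambda<\infty$. For covers of closed manifolds that are of determinant class, analytic and cellular $L^2$-torsion coincide (\cite{BFKM}, \cite[Theorem 3.149]{Lu}). Thus
\begin{equation}\label{cm}
2[G:\Gamma_0]\rho=\int_{\Gamma_0\backslash Z_T}\ell_{t_0}(x)\,dx+\frac12\int_{t_0}^\infty\int_{\Gamma_0\backslash Z_T}\Theta(t,x)\,dx\,\frac{dt}t .
\end{equation}

Fix $t_0$ and let $T\to\infty$. The first term of \eqref{cm} tends to $2\vol(\Gamma_0\backslash X)\ell^X_{t_0}$ by dominated convergence. The second is at most
$$\frac52\int_0^\infty N_T(\lambda)e^{-t_0\lambda}\frac{d\lambda}\lambda$$
in absolute value. We split this integral into three ranges, with $C$ in the endpoints taken from Lemma \ref{spec}(ii).
\begin{itemize}
\item[] For $\lambda\le e^{-2CT}$ we get at most $\int_0^{e^{-CT}}N_3(\lambda)\,d\lambda/\lambda$, which tends to $0$.
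\item[] For $e^{-2CT}\le\lambda\le1$ we get $O(t_0^{-\beta}+Te^{-\beta T})$, by Lemma \ref{spec}(i).
\item[] For $\lambda\ge1$ we get $O(e^{-t_0})$, since the trace of $e^{-\Delta}$ is bounded.
\end{itemize}
Letting finally $t_0\to\infty$ we obtain $\rho=\vol(G\backslash X)\,\tau$.

\section{The compact dual}\label{secfive}

Give $X$ and its compact dual $X^u=\SU(3)/\SO(3)$ the metrics defined by the trace form. We compute $\Theta$ first on $X^u$.

An irreducible representation of $\SU(3)$ is labelled by $y=(y_1,y_2,y_3)$, its highest weight plus $(1,0,-1)$, normalized by $\sum y_i=0$. Its Casimir eigenvalue is $|y|^2-2$ and its dimension is $\delta(y)=\frac12(y_1-y_2)(y_1-y_3)(y_2-y_3)$.

Consider a rotation with eigenvalues $z,z^{-1},1$, and put $q=2-z-z^{-1}$. On the tangent space $\mathfrak p$ its eigenvalues are $1,z^{\pm1},z^{\pm2}$. So $\sum(-1)^kk\Lambda^k\mathfrak p$ has character $q(z-z^{-1})^2$. The representation $y$ has character
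$$\frac{\sum_{a>0}\epsilon_a(z^a-z^{-a})}{q(z-z^{-1})},\qquad\epsilon_a=\sum_{w\in S_3,\ y_{w(1)}-y_{w(2)}=a}\sgn w .$$
The Weyl density of $\SO(3)$ is $q/2$. Taking the constant term of the product of these three expressions shows that $y$ occurs in the forms on $X^u$ with weighted multiplicity $\epsilon_2-2\epsilon_1$. (For the trivial representation this is $-5$, as it should be.)

By Kuga's lemma and the antisymmetry of $\delta$,
$$\vol(X^u)\,\Theta_{X^u}(t)=\sum_{y_1-y_2=2}\delta(y)e^{-t(|y|^2-2)}-2\sum_{y_1-y_2=1}\delta(y)e^{-t(|y|^2-2)},$$
where $y$ now runs over all integral weights. Write $y=(A+\frac\nu2,-A+\frac\nu2,-\nu)$. Then $\nu$ runs over a coset of $\frac23\ZZ$, and $|y|^2=2A^2+\frac32\nu^2$ and $\delta(y)=A(\frac94\nu^2-A^2)$. With $u=3t/2$, Poisson summation gives the asymptotic expansion as $t\to0$:
\begin{align*}
\vol(X^u)\,\Theta_{X^u}(t)&\sim\frac32\int_\RR\Bigl(\bigl(\tfrac94\nu^2-1\bigr)e^{-u\nu^2}-\bigl(\tfrac94\nu^2-\tfrac14\bigr)e^{-u(\nu^2-1)}\Bigr)d\nu\\
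&=-\frac32\sqrt{\frac\pi u}\Bigl(\frac{9(e^u-1)}{8u}-\frac{e^u}4+1\Bigr).
\end{align*}

On a symmetric space the coefficient of $t^{j-5/2}$ is a homogeneous polynomial of degree $j$ in the curvature tensor. It is therefore multiplied by $(-1)^j$ in passing from $X^u$ to $X$.

Only the fundamental series contributes to the Plancherel formula for $\Theta_X$, and its Plancherel density is a polynomial \cite[Section 5]{Olb}. So $t^{5/2}\Theta_X(t)$ is a finite sum of polynomials times exponentials, and is determined by its expansion at $0$. Hence
\begin{equation}\label{theta}
\vol(X^u)\,\Theta_X(t)=-\frac32\sqrt{\frac\pi u}\Bigl(\frac{9(1-e^{-u})}{8u}-\frac{e^{-u}}4+1\Bigr).
\end{equation}
The pure powers of $u$ contribute nothing to the regularized integral $\tau=\frac12\int_0^\infty\Theta_X\,dt/t$. The other terms give
$$\vol(X^u)\,\tau=-\frac34\sqrt\pi\Bigl(-\frac98\Gamma(-\tfrac32)-\frac14\Gamma(-\tfrac12)\Bigr)=\frac{3\pi}4 .$$

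For the invariant volume form defined by a Chevalley basis, $G\backslash\SL_3(\RR)$ has volume $\zeta(2)\zeta(3)$ \cite{Sie} and $\SU(3)$ has volume $16\pi^5$ \cite{Mac}. Dividing both by the volume of $\SO(3)$ gives $\vol(G\backslash X)/\vol(X^u)=\zeta(3)/(96\pi^3)$. Therefore $\vol(G\backslash X)\,\tau=\zeta(3)/(128\pi^2)$, which completes the proof of Proposition \ref{TWO}.

\medskip
(Here is the check on the normalization; it is not needed for the proof. In dimension $5$ the leading term of $\Theta$ is $-(4\pi t)^{-1/2}$ times the four-dimensional Gauss--Bonnet integrand $(|\mathrm{Rm}|^2-4|\mathrm{Ric}|^2+\mathrm{Scal}^2)/(32\pi^2)$. For $X$ the numerator is $75-180+225=120$, so the leading term is $-\frac{15}8\pi^{-5/2}t^{-1/2}$. Formula \eqref{theta}, with $\vol(X^u)=\sqrt{3/2}\,\pi^3$, gives the same value.)

\section{The Leray spectral sequence}\label{secsix}

The action of $\Gamma$ on $W$ gives a spectral sequence \cite{Bro}
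$$E^1_{p,q}=\bigoplus_{[\sigma^p]}H_q(\Gamma_{\sigma^p},\ZZ)\Rightarrow H_{p+q}(\Gamma,\ZZ),$$
whose row $q=0$ is the chain complex of $\Gamma\backslash W$. The stabilizers have bounded order, and by (F) only $o(I)$ orbits have a non-trivial one. So for fixed $q>0$ the group $E^1_{p,q}$ is finite of order $e^{o(I)}$. The kernel and cokernel of $H_n(\Gamma,\ZZ)\to H_n(\Gamma\backslash W,\ZZ)$ therefore have order $e^{o(I)}$, and
$$\log|H_n(\Gamma,\ZZ)_{\tors}|=\log T_n+o(I).$$

We have $T_0=1$, and $T_n=1$ for $n\ge3$ because $W$ is $3$-dimensional. Together with Lemma \ref{reg} this proves Theorem \ref{ONE}(ii). Lemmas \ref{reid}, \ref{limit} and \ref{reg} give
$$\log T_2\le\log T_2+\log R_3\le(\rho+o(1))I.$$
By Proposition \ref{TWO} this proves Theorem \ref{ONE}(i).

\medskip
The argument also shows what the missing lower bound would entail. If the conjectured limit is attained along a sequence of subgroups, then along it $\log R_3=o(I)$ and $I^{-1}\log\detp\partial_3\to\log\det\partial_3^{(2)}$.

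\section{The groups $\SL_n(\ZZ)$ at the prime $2$}\label{secseven}

Let $K\subset\SL_3(\ZZ_2)$ be the pro-$2$ group of matrices that are upper unitriangular modulo $4$. It has index $168\cdot2^8/4^3=672$.

The group $K$ is torsion-free. Indeed, suppose that $1+x\in K$ has square $1$, so that $x^2=-2x$. Reducing modulo $4$ shows that $x_{12}$ and $x_{23}$ are even. Hence $x^2\equiv0\pmod4$, and $x=-2e$ for an integral idempotent $e$. Modulo $2$ this idempotent is strictly upper triangular, so $e=0$.

It follows that $\FF_2[[K]]$ is a Noetherian domain \cite{AB}. The group $G\cap K$ is dense in $K$ and has the finite classifying space $(G\cap K)\backslash W$. By \cite{BLLS}, for $k\ge2$,
$$\dim H_j(\Gamma_3(2^k),\FF_2)=\beta_j\,[G\cap K:\Gamma_3(2^k)]+O(2^{7k}),$$
where $\beta_j$ is the rank of the $j$-th completed homology over $\FF_2[[K]]$. This rank is a non-negative integer.

On the other hand, the universal coefficient theorem, Lemma \ref{limit} and Theorem \ref{ONE} give
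$$\dim H_j(\Gamma,\FF_2)\le\Bigl(\frac{\zeta(3)}{128\pi^2\log2}+o(1)\Bigr)I.$$
Hence $\beta_j\le672\,\zeta(3)/(128\pi^2\log2)<0.93$, so $\beta_j=0$. This proves Theorem \ref{THREE}(i).

\medskip
For (ii) let $\St_n$ be the Steinberg module of $\SL_n(\QQ)$. For $k\ge2$, Borel--Serre duality \cite{BS} identifies $H^{n(n-1)/2}(\Gamma_n(2^k),\FF_2)$ with the coinvariants of $\Gamma_n(2^k)$ in $\St_n\otimes\FF_2$.

By Ash and Rudolph \cite{AR}, the apartment of the standard basis generates $\St_n$ as an $\SL_n(\ZZ)$-module. So the map $[v_1,v_2,v_3]\mapsto[v_1,v_2,v_3,e_4,\dots,e_n]$ on apartments makes $\St_n$ a quotient of the module induced from the $\SL_3(\ZZ)$-module $\St_3$. Taking coinvariants gives
$$\dim H^{n(n-1)/2}(\Gamma_n(2^k),\FF_2)\le\frac{|\SL_n(\ZZ/2^k)|}{|\SL_3(\ZZ/2^k)|}\,\dim H^3(\Gamma_3(2^k),\FF_2).$$
By part (i) the right-hand side is $O(2^{(n^2-9)k}\cdot2^{7k})$. This proves Theorem \ref{THREE}(ii).

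\end{document}
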